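\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\dbar}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\newenvironment{pf}{\noindent{\bf Proof:}}{\ \rule{5pt}{5pt}\medskip}

\begin{document}

\begin{center}
{\LARGE\bf Bergman-Einstein metrics on Stein spaces}
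\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small
\hspace{0.12\linewidth}
\begin{minipage}[t]{0.74\linewidth}
{\bf Abstract}\\
The Bergman metric of a normal Stein space $\Omega$ is the K\"ahler metric
obtained from the reproducing kernel of its square-integrable holomorphic volume
forms. If $\Omega$ has smooth, strictly pseudoconvex boundary and this metric
is Einstein, the boundary is known to be locally CR-diffeomorphic to a sphere.
We show that $\Omega$ is then biholomorphic to a ball, in every dimension
$n\geq2$. This proves a conjecture of Huang and Xiao. The proof iterates a
contraction of the sphere and extends CR-maps to the Stein filling, in order to
continue the Bergman kernel to a point where two of its polar divisors meet.
The Einstein equation fails at such a point.

\medskip
{\bf Keywords:} Bergman metric, K\"ahler-Einstein metric, Stein space,
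spherical CR-manifold, holomorphic contraction.
\end{minipage}
}

\tableofcontents

\section{Introduction}

\subsection{Bergman-Einstein metrics and Stein spaces}

This paper determines the strictly pseudoconvex Stein spaces whose
Bergman metric is Einstein. Singularities are allowed, and they are the source
of the difficulty.

\begin{definition}
A {\bf strictly pseudoconvex Stein space} is a connected normal Stein space
$\Omega$ of dimension $n\geq2$, relatively compact in a larger normal space,
whose boundary $M$ is a smooth, strictly pseudoconvex hypersurface in the
regular part of that space.
\end{definition}

Such a space has finitely many singular points. Let $A^2(\Omega)$ be the
Hilbert space of square-integrable holomorphic $n$-forms on $\Omega_\reg$, and
$\sigma_j$ an orthonormal basis. The {\bf Bergman kernel} is
$K=\sum\sigma_j\otimes\bar\sigma_j$, and the {\bf Bergman metric} is the
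real-analytic K\"ahler metric $\sqrt{-1}\,\partial\dbar\log K$ on $\Omega_\reg$.

For the unit ball $B\subset\C^n$, this metric is Einstein. Cheng \cite{C}
conjectured that no other strictly pseudoconvex domain in $\C^n$ has this
property. His conjecture was proved in \cite{FW}, \cite{NS} for $n=2$, and in
\cite{HX1} for all $n$. Huang and Li \cite{HL} extended it to Stein manifolds.
Huang and Xiao (\cite{HX2}; see also \cite{GSa}) conjectured that the answer to
the following question is positive.

\begin{question}\label{question}
Let $\Omega$ be a strictly pseudoconvex Stein space whose Bergman metric is
Einstein. Is $\Omega$ biholomorphic to the ball?
\end{question}

We answer it in all dimensions.

\begin{theorem}\label{main}
Let $\Omega$ be a strictly pseudoconvex Stein space of dimension $n\geq2$.
Then the following conditions are equivalent.
\begin{description}
\item[(i)] The Bergman metric is Einstein on $\Omega_\reg$.
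\item[(ii)] $\Omega$ is biholomorphic to the unit ball in $\C^n$.
\end{description}
\end{theorem}

We prove Theorem \ref{main} in Subsection \ref{sub_general}, except when the
boundary is covered by a sphere. That case is treated in Subsection
\ref{sub_finite}.

\begin{corollary}
Let $X$ be a relatively compact, smoothly bounded, strictly pseudoconvex domain
in a complex manifold of dimension $n\geq2$. The Bergman metric of $X$ is
defined and Einstein on some non-empty open set if and only if the Remmert
reduction of $X$ is a ball.
\end{corollary}

\begin{pf}
The Remmert reduction is a strictly pseudoconvex Stein space with the same
square-integrable holomorphic $n$-forms. By analyticity, its Bergman metric is
Einstein everywhere once it is Einstein on an open set.
\end{pf}

\begin{remark}
The earlier results on singular spaces concern quotients $B/\Gamma$ by finite
groups acting freely on the sphere. A non-trivial quotient was shown not to be
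Bergman-Einstein by Ebenfelt, Xiao and Xu \cite{EXX} for abelian $\Gamma$, by
Ganguly and Sinha \cite{GSi} for $n=2$, and by Ganguly and Sahi \cite{GSa} in
general. This answers Question \ref{question} when the boundary has a
real-algebraic realization \cite{GSa}. Theorem \ref{main} needs no assumption
on the boundary. Subsection \ref{sub_finite} also gives an independent proof
for finite quotients.
\end{remark}

\subsection{Spherical boundaries and contractions}

A CR-manifold is called {\bf spherical} if it is locally CR-diffeomorphic to
the sphere $S=\partial B$. Apart from classical results, we use only the
following theorem.

\begin{theorem}\label{HL} (Huang-Li, \cite{HL})
If the Bergman metric of a strictly pseudoconvex Stein space is Einstein on the
regular part, then the boundary is spherical.
\end{theorem}

This leaves many spaces to exclude.

\begin{example}
Let $\Gamma\subset PU(1,n)$ be a discrete group which acts freely and cocompactly
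on its non-empty domain of discontinuity in $S$, and such that $B/\Gamma$ has
no cusps. The Remmert reduction of $B/\Gamma$ is a Stein space with spherical
boundary. It is singular in general, and $\Gamma$ may be infinite.
\end{example}

On a singular space, the Bergman metric is not complete on the regular part and
the kernel may vanish at the singular points. Therefore, one cannot appeal to
the uniqueness of complete K\"ahler-Einstein metrics.

Our proof shares two ingredients with an argument of Ornea and Verbitsky \cite{OV}. They extend a
transversal CR-flow to the Stein filling, where it yields a holomorphic
contraction. Iterating the contraction, they enlarge the filling to an algebraic
cone. The boundary of $\Omega$ need not have any symmetries. However, it has
local contractions, namely the Heisenberg dilations, and these can be iterated
as well.

We apply the dilations to a CR-map from a maximal half-space in $S$ to $M$.
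Unless $M$ is covered by the sphere, this gives a complex hyperplane section of
$S$ whose image in $M$ has a double point (Section \ref{sec_contr}). The
map extends to the filling. The kernel $K(z,w)$ can then be continued in $w$
outside the ball, up to the point dual to this hyperplane (Section
\ref{sec_cont}). There the double point gives two polar divisors which cross.
In Section \ref{sec_poles} we show that this contradicts the Einstein equation.

\begin{remark}
Rescaling near a point where a developing map cannot be inverted is a method of
Fried \cite{Fr}, used in CR-geometry by Miner \cite{Mi}. Our half-spaces are
analogues of the maximal balls of Kulkarni and Pinkall \cite{KP}. Lemma
\ref{formula} is a weighted Cauchy formula of the kind studied in \cite{BA}.
Lemma \ref{MA} is well known and goes back to \cite{FW}; we include a proof
suited to our setting.
\end{remark}

\section{Spherical CR-manifolds}

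\subsection{The sphere and its automorphisms}

We begin by fixing the notation. Let $V=\C^{n+1}$, with the Hermitian form
\[
\langle z,w\rangle=z_0\bar w_0-z_1\bar w_1-\dots-z_n\bar w_n.
\]
Then $B\subset\PP^n$ is the set of positive lines and $S$ is the set of null
lines. On $\bar B$ we use the affine coordinates with $z_0=1$. The group
$G=SU(1,n)$ acts on $\bar B$. By the theorem of Poincar\'e, Tanaka and
Chern-Moser (see \cite{CM}), every CR-diffeomorphism between connected open
subsets of $S$ is induced by an element of $G$.

We identify holomorphic $n$-forms on open subsets of $\PP^n$ with functions
on $V$ which are homogeneous of degree $-n-1$. This identification is
$G$-equivariant. Using the Lebesgue measure $d\lambda$, the Bergman kernel of the
ball is
\[
K_B(z,w)=c_n\langle z,w\rangle^{-n-1},\qquad c_n=n!/\pi^n .
\]

We also use coordinates $v=(a,y,b)\in\C\times\C^{n-1}\times\C$ on $V$, in which
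$\langle v,v\rangle=2\Re(a\bar b)-|y|^2$. Put $o=[1:0:0]$ and $\infty=[0:0:1]$.
Setting $a=1$, the functions $(y,\Im b)$ identify $S\setminus\{\infty\}$ with
$\R^{2n-1}$. The words ``Euclidean ball'' refer to this identification.
The Heisenberg translations are elements of $G$ which fix $\infty$, act
transitively on its complement, and act on $y$ by translations. The {\bf dilations}
\[
\delta_t(a,y,b)=(e^ta,\,y,\,e^{-t}b)
\]
belong to $G$, and contract $S\setminus\{\infty\}$ to $o$ as $t\to+\infty$.

\begin{remark}\label{NS}
Every element of $G$ is a product $k\delta_tk'$, with $k,k'$ in a fixed compact
subgroup. Therefore, an unbounded sequence $g_j\in G$ has a subsequence for which
there are points $\eta^\pm\in S$ such that $g_j\to\eta^+$ locally uniformly on
$S\setminus\{\eta^-\}$, and $g_j^{-1}\to\eta^-$ locally uniformly on
$S\setminus\{\eta^+\}$.
\end{remark}

\begin{definition}
An element $g\in G$ is {\bf quadratic} if $\Id,g,g^2$ are linearly dependent in
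$\operatorname{End}V$.
\end{definition}

\begin{lemma}\label{quadratic}
Let $g\in G$.
\begin{description}
\item[(i)] If $g$ has an eigenvalue of modulus $\neq1$, it is not quadratic.
\item[(ii)] If $g$ is quadratic and $o$ is its only fixed point in $S$, then $g$
preserves the function $y_1/b$.
\item[(iii)] Suppose that $g$ is not quadratic. Let $L$ be either $g^2$, or an element of
$G$ proportional neither to $\Id$ nor to $g$. Then $z,gz,Lz$ are linearly
independent for generic $z\in V$.
\end{description}
\end{lemma}

\begin{pf}
(i) If $\mu$ is such an eigenvalue, then so is $1/\bar\mu$, and their
eigenvectors are null. These span a plane of signature $(1,1)$. Its orthogonal
complement is definite and non-zero, and gives a third eigenvalue, of modulus 1.

(ii) By (i), all eigenvalues have modulus 1. Multiply $g$ by a scalar so that it
fixes the vector $o=(1,0,0)$. If $g$ has two eigenvalues, it is diagonalizable
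with orthogonal eigenspaces. The eigenspace containing $o$ is then non-degenerate
and indefinite, so it contains other null lines, which is excluded. Hence
$N=g-\Id$ satisfies $N^2=0$. From $g^*=g^{-1}=\Id-N$ we get $N^*=-N$. Therefore,
each vector $Nv$ is null and orthogonal to $o$, that is, proportional to $o$.

(iii) Otherwise $z\wedge gz\wedge Lz\equiv0$. Outside the eigenspaces of $g$, we
can write $Lz=\alpha(z)z+\beta(z)gz$, where $\alpha,\beta$ are holomorphic and
homogeneous of degree 0. The eigenspaces have codimension at least 2, because a
scalar plus an operator of rank one is quadratic. So $\alpha$ and $\beta$ are
constant. For $L=g^2$, this is a contradiction. For $L\in G$, we have
$\alpha\beta\neq0$, and $L^*L=\Id$ gives
\[
\bar\alpha\beta\,g^2+(|\alpha|^2+|\beta|^2-1)\,g+\alpha\bar\beta\,\Id=0,
\]
again a contradiction.
\end{pf}

\subsection{Charts and Stein fillings}

\begin{definition}
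Let $M$ be a spherical CR-manifold of dimension $2n-1$. A {\bf chart} is a local
CR-diffeomorphism from a connected open subset of $S$ to $M$. It is not required
to be injective.
\end{definition}

Suppose that $\psi,\psi'$ are charts and $\psi(p)=\psi'(p')$. Then there is $g\in G$
such that $gp=p'$ and $\psi=\psi'g$ near $p$. It is unique up to a scalar, and we
call it the {\bf transition}. It follows that two charts which agree near a point
agree on every connected open set which contains this point and on which both are
defined. We use this uniqueness repeatedly.

Consider the hyperplanes $H_\tau=\{z_1=\tau z_0\}$, and the compact set
\[
A=\{z\in\bar B\ \ |\ \ z_1\in[0,1]\}
\]
swept out by them for $0\leq\tau\leq1$. It contains the point $e_1=(1,0,\dots,0)\in S$.
For $U\subset\C$, put $B_U=\{z\in\bar B\ |\ z_1\in U\}$. A chart defined near
$A\cap S$ is defined on $B_U\cap S$ for some convex open neighbourhood $U$ of $[0,1]$.

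\begin{proposition}\label{filling}
Let $\Omega$ be a strictly pseudoconvex Stein space with spherical boundary $M$,
$U$ a convex open neighbourhood of $[0,1]$, and $\psi:B_U\cap S\to M$ a chart. Then
$\psi$ extends to a map $\Psi:B_U\to\bar\Omega$ with the following properties.
\begin{description}
\item[(i)] $\Psi$ maps $B_U\cap B$ holomorphically to $\Omega$, and is a local
diffeomorphism of manifolds with boundary near $B_U\cap S$.
\item[(ii)] The set $\Sigma=\Psi^{-1}(\operatorname{Sing}\Omega)$ meets each compact
subset of $B_U$ in a finite set, and $\Psi$ is locally biholomorphic on
$(B_U\cap B)\setminus\Sigma$.
\item[(iii)] On each compact subset of $B_U$, the fibres of $\Psi$ have bounded
cardinality.
\end{description}
\end{proposition}

\begin{pf}
Embed a Stein neighbourhood $\Omega'$ of $\bar\Omega$ as a closed subvariety
in $\C^m$. We may write $\Omega=\{\rho<0\}$, where $\rho$ is continuous and
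plurisubharmonic on $\Omega'$. By Lewy's theorem (see \cite{Bo}), $\psi$ extends
holomorphically to a collar of $B_U\cap S$ in $B_U$, smoothly up to the boundary.
The extension is a local diffeomorphism along $B_U\cap S$.

Now apply the Cauchy formula in the variable $z_n$. The discs
$\{(z_1,\dots,z_{n-1})=\mathrm{const}\}$ are parametrized by a convex set, and those
near $e_1$ lie in the collar. As in Hartogs' theorem, we obtain a holomorphic
extension to $B_U\cap B$. It takes values in $\Omega'$ by the identity theorem,
and in $\Omega$ by the maximum principle for $\rho\circ\Psi$. This proves (i).

Let $\Sigma'$ be the set of interior points at which $\Psi$ is not a local
biholomorphism to $\Omega_\reg$. It is analytic and misses a collar. Therefore, the
map $z_1:\Sigma'\to U\cap\{|z_1|<1\}$ is proper. A component of positive dimension
cannot be compact, so it would be mapped onto this connected set. This is
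impossible, because the fibres of $z_1$ near $e_1$ lie in the collar. Hence
$\Sigma'$ is discrete. Since $n\geq2$, a Jacobian has no isolated zeros, and
$\Sigma'=\Sigma$. This proves (ii).

Finally, $\Psi$ is injective near each point outside $\Sigma$, and finite near
each point of $\Sigma$. This gives (iii).
\end{pf}

\section{Contractions and hyperplane sections}\label{sec_contr}

\subsection{Double points}

\begin{definition}\label{double}
A {\bf double point} of a spherical CR-manifold consists of a chart $\psi$ defined
near $A\cap S$, and two distinct points $p,p'\in H_0\cap S$ with
$\psi(p)=\psi(p')$, such that the transition from $p$ to $p'$ is not quadratic.
\end{definition}

A chart can be composed with any element of $G$. Therefore, in this definition
we may replace the pair $(A,H_0)$ by any of its $G$-translates. For example,
$(\{z_1\in[r,1]\},H_r)$ is such a translate for each $r\in(-1,1)$.

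\begin{theorem}\label{alternative}
Let $M$ be a compact spherical CR-manifold of dimension $2n-1\geq3$. Then either
there is a chart defined on the whole sphere $S$, or $M$ has a double point.
\end{theorem}

The proof occupies the rest of this section. We assume throughout that no chart is
defined on the whole sphere.

\subsection{A maximal half-space}

Let $P_r\subset S\setminus\{\infty\}$ be the half-space $\{\Re y_1>r\}$, where
$a=1$. The half-space $P=P_0$ is invariant under the dilations.

\begin{lemma}\label{halfspace}
There is a chart $\psi:P\to M$ which does not extend to a neighbourhood of $o$.
\end{lemma}

\begin{pf}
Take a chart $\psi_0$ defined on $S\setminus Q$, where $Q$ is a closed Euclidean
ball. Let $r_0$ be the infimum of those $r$ for which some chart on $P_r$ agrees
with $\psi_0$ on $P_r\setminus Q$. Large values of $r$ have this property. If
$r_0=-\infty$, we obtain a chart on $S$. So $r_0$ is finite, and we have a chart
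$\psi$ on $P_{r_0}$.

Suppose that $\psi$ extends to a Euclidean ball around each point of the
hyperplane $\partial P_{r_0}$. The intersection of two such balls is convex, and
meets $P_{r_0}$ if it is non-empty. Hence the extensions agree. Outside a compact
set we can take balls of radius 1, using $\psi_0$. Therefore, $\psi$ extends to
$P_r$ for some $r<r_0$. The extension agrees with $\psi_0$ on the connected set
$P_r\setminus Q$, which contradicts the choice of $r_0$.

Thus $\psi$ does not extend near some point of $\partial P_{r_0}$. A Heisenberg
translation moves this point to $o$, and $P_{r_0}$ to $P$.
\end{pf}

\subsection{Iterating the contraction}

We now prove Theorem \ref{alternative}. Let $\psi$ be as in Lemma \ref{halfspace}, and
let $\xi\in P$ be the point with $a=b=1$, $y=(\sqrt2,0,\dots,0)$. Since $M$ is
compact, there are $t_j\to\infty$ such that $\psi(\delta_{t_j}\xi)$ converges.
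Choose an injective chart $\theta:D\to M$ on a small ball $D\subset S$ with
centre $\eta$, such that $\theta(\eta)$ is the limit. For large $j$ there are
$g_j\in G$ with
\begin{equation}\label{gj}
\psi\,\delta_{t_j}=\theta\,g_j\ \text{ near }\xi,\qquad g_j\xi\to\eta .
\end{equation}
After passing to a subsequence, either $g_j$ converges in $G$, or we are in the
situation of Remark \ref{NS}.

\medskip\noindent{\bf Case 1: $g_j$ converges.}
Then \eqref{gj} holds on a fixed neighbourhood of $\xi$. Take $k\gg j\gg1$, and put
\[
T=t_k-t_j,\qquad f=g_k^{-1}g_j,\qquad g=\delta_Tf .
\]
We can make $T$ arbitrarily large and $f$ arbitrarily close to $\Id$. The chart
$\psi'=\psi\delta_{t_j}$ is defined on $P$. It satisfies $\psi'g=\psi'$ on a
neighbourhood $N$ of $\xi$ which does not depend on $j$ and $k$. Moreover,
$|\tr g|>n+1$, so $g$ is not quadratic, by Lemma \ref{quadratic} (i).

Consider the hyperplanes
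\[
E_\kappa=\{y_1=\kappa(e^{-T}a+b)\},\qquad
g^{-1}E_\kappa=f^{-1}\{y_1=\kappa(a+e^{-T}b)\}
\]
for real $\kappa$. Let $p_\kappa$ be their intersection with the plane
$y_2=\dots=y_{n-1}=0$. In the limit $T=\infty$, $f=\Id$, this intersection is
transversal, and it is the point $a=b=1$, $y_1=\kappa$. This point lies in $B$ for
$0<\kappa<\sqrt2$, equals $\xi$ for $\kappa=\sqrt2$, and lies outside $\bar B$ for
$\kappa>\sqrt2$. By the intermediate value theorem, for large $T$ and $f$ close
to $\Id$ there is $\kappa$ near $\sqrt2$ such that $p=p_\kappa$ lies in
$N\subset S$. Both $p$ and $p'=gp$ belong to $E_\kappa$. They are distinct, because
$p'$ is close to $o$.

It remains to check that $\psi'$ is defined on a large enough set. For $s\geq\kappa$,
the hyperplane $E_s$ does not contain $\infty$. On $E_s\cap S$ we may put $a=1$, and then
\[
\Re y_1=s(e^{-T}+\Re b)>0 .
\]
So $E_s\cap S\subset P$. Finally, with $\varepsilon=e^{-T}$, we have
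\[
2\Re(a\bar b)=\frac{|\varepsilon a+b|^2-|\varepsilon a-b|^2}{2\varepsilon}.
\]
Hence there are standard coordinates on $V$ in which
$z_0=(\varepsilon a+b)/\sqrt{2\varepsilon}$ and $z_1=y_1$. In these coordinates,
$\bigcup_{s\geq\kappa}E_s\cap\bar B=\{z_1\in[r,1]\}$ and $E_\kappa=H_r$ for some
$r\in(0,1)$. We have found a double point.

\medskip\noindent{\bf Case 2: $g_j$ diverges, and $\eta^-\neq\xi$.}
We show that this cannot happen. We have $\eta^+=\eta$.

Suppose that $\eta^-=\infty$. Take a Euclidean ball $N$ centred at $o$ and containing
$\xi$. For large $j$, the chart $\theta g_j$ is defined on $N$, and agrees with
$\psi\delta_{t_j}$ on the connected set $N\cap P$. Thus $\psi$ extends near $o$,
a contradiction.

Suppose that $\eta^-\neq\infty$. Take a small closed Euclidean ball $N$ around
$\eta^-$, not containing $\xi$. For large $j$, the equality \eqref{gj} holds on the connected set
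$P\setminus N$. For each $q\in P$, the points $\delta_{t_j}^{-1}q$ tend to
$\infty$. Therefore,
\[
\psi(q)=\theta(g_j\delta_{t_j}^{-1}q)\longrightarrow\theta(\eta).
\]
So $\psi$ is constant, which is absurd.

\medskip\noindent{\bf Case 3: $g_j$ diverges, and $\eta^-=\xi$.}
The chart $\theta_j=\psi\delta_{t_j}g_j^{-1}$ is defined on $g_jP$, and agrees with
$\theta$ near $g_j\xi$. Any compact subset of $S\setminus\{\eta^+\}$ lies in $g_jP$
for large $j$.

If $\eta^+=\eta$, then $D\cup g_jP=S$ for large $j$. Since $H_1(S)=0$, the intersection
$D\cap g_jP$ is connected, by the Mayer-Vietoris sequence. Then $\theta$ and
$\theta_j$ define a chart on $S$, which is excluded.

Hence $\eta^+\neq\eta$. For large $j$, the charts $\theta_j$ agree with $\theta$ on a
fixed neighbourhood of $\eta$. They therefore define a chart $\theta_\infty$ on
$S\setminus\{\eta^+\}$. The chart $\theta_\infty g_j\delta_{t_j}^{-1}$ is defined
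on the complement of one point, and agrees with $\psi$ on $P$ minus this point.
Since $\psi$ does not extend near $o$, the point is $o$. From now on we regard
$\psi$ as a chart on $S\setminus\{o\}$.

The points $p_j=\delta_{t_j}g_j^{-1}\eta$ all satisfy $\psi(p_j)=\theta(\eta)$. Since
$g_j^{-1}\eta\to\xi$, the function $y_1/b$ takes the value $e^{t_j}(\sqrt2+o(1))$
at $p_j$. Choose two of these points, $p$ and $p'$, at which $y_1/b$ has different
values, and let $g$ be the transition from $p$ to $p'$.

The equality $\psi g=\psi$ holds on $S\setminus\{o,g^{-1}o\}$. We have $go=o$, since
otherwise $\psi g$ would extend $\psi$ near $o$. Also, $g$ has no other fixed point in
$S$: near such a point $\psi$ is injective, and $g$ would be the identity.
By Lemma \ref{quadratic} (ii), $g$ is not quadratic.

The points $o,p,p'$ are not collinear, because $y_1/b$ is constant on lines through
$o$. Choose a hyperplane which contains $p$ and $p'$, but not $o$. It meets $B$, so
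we may change coordinates to make it $H_0$. Then $z_1(o)\neq0$. After rotating the
coordinate $z_1$, we have $o\notin A$. This gives a double point, and completes the
proof of Theorem \ref{alternative}. \rule{5pt}{5pt}

\section{Continuation of the Bergman kernel}\label{sec_cont}

\subsection{A reproducing formula}

Let $U$ be a neighbourhood of $[0,1]$ as above, and let $\chi$ be a smooth real function
with compact support in $U$. We regard $\chi$ as a function of $z_1$.

\begin{lemma}\label{formula}
Let $f$ be holomorphic on $B_U\cap B$, and square-integrable on compact subsets of
$B_U$. Let $w\in B$ be a point near which $\chi\equiv1$. Then
\begin{equation}\label{repr}
f(w)=c_n\int_B\frac{\chi f\,d\lambda(z)}{\langle w,z\rangle^{n+1}}
-\frac{c_n}{n}\int_B\frac{\partial\chi}{\partial\bar z_1}\,
\frac{(1-|z_1|^2)\,f\,d\lambda(z)}{(z_1w_0-w_1)\langle w,z\rangle^{n}} .
\end{equation}
\end{lemma}

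\begin{pf}
Both sides are homogeneous of degree $-n-1$ in $w$, so we put $w_0=1$. Replacing
$f(z)$ by $f(rz)$ and letting $r\to1$, we may assume that $f$ is holomorphic near
$\supp\chi\cap\bar B$. Write $z=(\zeta,z')$ and $w=(w_1,w')$, and put
\[
\rho=1-|\zeta|^2,\qquad q=1-w_1\bar\zeta,\qquad t=\rho/q,\qquad s=w'\cdot\bar z' .
\]
Since $|q|^2\geq\rho(1-|w_1|^2)$, we have $|tw'|^2<\rho$ for $|\zeta|<1$. The function
$\chi(\zeta)\,t^nf(\zeta,tw')$ vanishes on the unit circle, and equals $f(w)$ at
$\zeta=w_1$. Also, $\partial t/\partial\bar\zeta=(w_1-\zeta)/q^2$. The
Cauchy-Pompeiu formula gives
\[
f(w)=\frac1\pi\int_{|\zeta|<1}\frac{\chi}{q^2}\,
\frac{\partial}{\partial t}\big(t^nf(\zeta,tw')\big)\,d\lambda
-\frac1\pi\int_{|\zeta|<1}\frac{\partial\chi}{\partial\bar\zeta}\,
\frac{t^nf(\zeta,tw')}{\zeta-w_1}\,d\lambda .
\]
The Bergman formula in the ball $\{|z'|^2<\rho\}\subset\C^{n-1}$ reads
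\[
t^nf(\zeta,tw')=c_{n-1}\int f(\zeta,z')\,\frac{\rho\,t^n}{(\rho-ts)^n}\,d\lambda(z').
\]
At $t=\rho/q$, this kernel equals $\rho(q-s)^{-n}$, and its derivative in $t$ equals
$nq^2(q-s)^{-n-1}$. Since $q-s=\langle w,z\rangle$ and $c_{n-1}/\pi=c_n/n$, we obtain
\eqref{repr}.
\end{pf}

\subsection{Poles of the kernel}

Let $\Omega$ be a strictly pseudoconvex Stein space with spherical boundary, $\psi$ a
chart defined near $A\cap S$, and $\Psi$ its extension (Proposition \ref{filling}).
We write $K(z,w)$ for the pullback of the Bergman kernel of $\Omega$ under
$\Psi\times\Psi$. Consider the points
\[
q_\tau=[\tau:1:0:\dots:0],\qquad 0\leq\tau\leq2 .
\]
The point $q_\tau$ is orthogonal to $H_\tau$. It lies in $B$ for $\tau>1$, and $q_1=e_1$.

\begin{proposition}\label{continuation}
Let $p\in A\cap S$. Let $p_0=p,p_1,\dots,p_N$ be all the points of $A\cap S$ with the
same image as $p$, and $g_i$ the transition from $p$ to $p_i$, with $g_0=\Id$.
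Then there are a connected neighbourhood $W\subset\PP^n$ of the arc $\{q_\tau\}$, and
a connected set $Z$, which is the intersection of $B$ with an open neighbourhood of
$p$, such that
\begin{equation}\label{poles}
K(z,w)=c_n\Big(\sum_{i=0}^N\langle g_iz,w\rangle^{-n-1}+h(z,w)\Big),
\qquad z\in Z,\ \ w\in W\cap B .
\end{equation}
Here $h$ is holomorphic in $(z,\bar w)$ on all of $Z\times W$, and $h(\cdot,w)$ is
bounded in $L^2(Z)$, locally uniformly in $w\in W$.
\end{proposition}

\begin{pf}
{\bf Step 1.} Choose $\chi$ equal to 1 near $[0,1]$. By Proposition \ref{filling} (ii),
we may assume that $\chi$ is locally constant near $\Sigma$. Write \eqref{repr}
as a Hermitian product,
\[
f(w)=(f,\,k_w+l_w)_{L^2(B)},\qquad k_w=\chi\,K_B(\cdot,w).
\]
We regard $k_w$ and $l_w$ as $(n,0)$-forms. The forms $l_w$ and
$\dbar k_w=\dbar\chi\wedge K_B(\cdot,w)$ are supported in $\supp d\chi$.

For $w=q_\tau$, their denominators are, up to conjugation, products of the factors
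$\tau-z_1$ and $\tau z_1-1$. On $\bar B$, these can vanish only if $z_1\in[0,1]$,
hence not on $\supp d\chi$. Therefore, $l_w$ and $\dbar\chi\wedge K_B(\cdot,w)$ are
bounded forms which depend antiholomorphically on $w$ in a neighbourhood $W$ of the
whole arc. We take $W$ so thin that $\chi\equiv1$ on $W\cap B$.

\medskip\noindent{\bf Step 2.} The map $\Psi:\supp\chi\cap B\to\Omega$ is proper, has fibres of
bounded cardinality, and is locally biholomorphic over $\Omega_\reg$. So a form
supported in $\supp\chi$ has a direct image $\Psi_*$, obtained by summing over the
sheets. This operation commutes with $\dbar$. On $(n,0)$-forms it is bounded in $L^2$,
and adjoint to the pullback.

Let $\Pi$ be the orthogonal projection to $A^2(\Omega)$. For $\sigma\in A^2(\Omega)$, the
form $\Psi^*\sigma$ extends holomorphically across $\Sigma$, and Lemma \ref{formula}
applies to it. We obtain
\begin{equation}\label{proj}
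K(\cdot,w)=\Psi^*\,\Pi\,\Psi_*(k_w+l_w),\qquad w\in W\cap B .
\end{equation}

Equip $\Omega_\reg$ with the K\"ahler metric induced by the embedding in $\C^m$. This
metric has a bounded potential, and $\Omega_\reg$ also carries a complete K\"ahler
metric. By the H\"ormander-Demailly estimate \cite{D}, every square-integrable
$\dbar$-closed $(n,1)$-form $\beta$ can be written as $\dbar u$ with $\|u\|\leq C\|\beta\|$.
Let $R\beta$ be the solution orthogonal to $A^2(\Omega)$. Then $R$ is a bounded linear
operator, and $\Pi u=u-R\dbar u$ whenever $u$ and $\dbar u$ are square-integrable.

Put $\beta_w=\Psi_*(\dbar\chi\wedge K_B(\cdot,w))$. Near the compact set
$\supp d\chi\cap\bar B$, the map $\Psi$ is a local diffeomorphism up to the boundary.
Hence $\beta_w$, $w\in W$, is an antiholomorphic family of square-integrable
$\dbar$-closed forms. Now \eqref{proj} becomes
\begin{equation}\label{split}
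K(\cdot,w)=\Psi^*\Psi_*k_w+\Psi^*\big(\Pi\Psi_*l_w-R\beta_w\big).
\end{equation}
The expression in brackets is an antiholomorphic function of $w\in W$ with values in $L^2$.

\medskip\noindent{\bf Step 3.} The points of $\supp\chi\cap\bar B$ with the same image as $p$
lie in $S$, and there are finitely many of them. List them as
$p_0,\dots,p_N,p_{N+1},\dots,p_{N'}$, with transitions $g_i$. By uniqueness of the
holomorphic extension, $\Psi g_i=\Psi$ near $p$ in $\bar B$. By compactness, for $z$ near
$p$, every point of $\supp\chi$ with the same image as $z$ is one of the $g_iz$.
Therefore, if $Z$ is small,
\[
\Psi^*\Psi_*k_w(z)=c_n\sum_{i=0}^{N'}\chi(g_iz)\,\langle g_iz,w\rangle^{-n-1},
\qquad z\in Z .
\]
For $i\leq N$ we have $\chi(g_iz)=1$. For $i>N$ we have $p_i\notin A$, so that
$\langle p_i,q_\tau\rangle\neq0$ for all $\tau\in[0,2]$. After shrinking $Z$ and $W$, the
terms with $i>N$ are bounded and antiholomorphic in $w\in W$.

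Together with \eqref{split}, this gives \eqref{poles}, where $w\mapsto h(\cdot,w)$ is an
antiholomorphic map from $W$ to $L^2(Z)$. For $w\in W\cap B$, it takes values in the closed
subspace of holomorphic functions. By the identity theorem, it does so for all $w\in W$.
Hence $h$ is holomorphic in $(z,\bar w)$.
\end{pf}

\section{The Einstein equation and polar divisors}\label{sec_poles}

\subsection{The Monge-Amp\`ere equation}

\begin{lemma}\label{MA}
Let $\Omega$ be a strictly pseudoconvex Stein space with spherical boundary, whose Bergman
metric is Einstein. Then, in any local coordinates on the two factors of
$\Omega_\reg\times\Omega_\reg$,
\begin{equation}\label{E}
\det\Big(\frac{\partial^2\log K(z,w)}{\partial z_i\,\partial\bar w_j}\Big)
=\frac{(n+1)^n}{c_n}\,K(z,w).
\end{equation}
\end{lemma}

\begin{pf}
The two sides transform in the same way under changes of coordinates, and are
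meromorphic in $(z,\bar w)$. It suffices to prove \eqref{E} on an open subset of the
diagonal. Let $F$ be the ratio of the two sides on the diagonal. The Bergman metric
$\omega$ satisfies
\[
\operatorname{Ric}=-\omega-\sqrt{-1}\,\partial\dbar\log F .
\]

An element of $G$ moves $A\cap S$ into the domain of any given chart. So we can apply
Proposition \ref{continuation}, with $p=e_1$. It shows that $(K-K_B)(\cdot,w)$ is bounded
in $L^2$ on a neighbourhood of $e_1$ in $B$, uniformly for $w\in B$ near $e_1$.

Let $x_\nu\in B$ converge to a point of $S$ near $e_1$, and choose $\phi_\nu\in G$ with
$\phi_\nu(0)=x_\nu$. On the ball of radius $1/2$, the maps $\phi_\nu$ converge to a
constant and their Jacobians tend to 0. The kernel $K_B$ is $G$-invariant. Hence the
pullback of $K-K_B$ under $\phi_\nu\times\phi_\nu$ tends to 0 in $L^2$ in the first
variable, uniformly in the second. By the Cauchy estimates, the pullback of $K$
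converges to $K_B$ near $(0,0)$, with all derivatives.

The ball has $\operatorname{Ric}=-\omega$ and $F=1$. It follows that the Einstein constant
of $\Omega$ is $-1$, and that $F(x_\nu)\to1$. Thus $\log F$ is pluriharmonic and tends to 0
at the points of $S$ near $e_1$. By the maximum principle on the slices
$\{z_1=\mathrm{const}\}$, it vanishes near $e_1$.
\end{pf}

\subsection{Two poles cannot cross}

\begin{proposition}\label{cross}
Let $g_0=\Id$, $g_1=g$, $g_2,\dots,g_N\in G$ be pairwise non-proportional, with $g$ not
quadratic. Let $p,q\in\PP^n$ satisfy $gp\neq p$ and
$\langle p,q\rangle=\langle gp,q\rangle=0$. Let $Z\subset\PP^n$ be an open set with $p$ in its
closure, and $W$ a neighbourhood of $q$. If $h$ is holomorphic in $(z,\bar w)$ on
$Z\times W$, then
\[
K=c_n\Big(\sum_{i=0}^N\langle g_iz,w\rangle^{-n-1}+h(z,w)\Big)
\]
does not satisfy \eqref{E} on $Z\times W$.
\end{proposition}

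\begin{pf}
Assume that it does. We use the covector $\zeta=\langle\cdot,w\rangle\in V^*$ as the
second variable, so that all functions become holomorphic. Put $\alpha=\zeta(z)$ and
$\beta=\zeta(gz)$. In dual coordinates on $V$ and $V^*$, let
\[
\Box=\sum_{i=0}^n\frac{\partial^2}{\partial z_i\,\partial\zeta_i}.
\]

\noindent{\bf Step 1.} Write $K=c_n(\alpha^{-n-1}+f)$. We claim that
\begin{equation}\label{box}
\Box f=0\ \text{ on }\{\alpha=0\},\ \text{ wherever $f$ is holomorphic.}
\end{equation}
It is enough to check this in the affine coordinates $z_0=w_0=1$, where
$\alpha=1-z\cdot\bar w$. Put $u=\alpha^{n+1}f$, so that $K=K_B(1+u)$. The Hessian of
$-\log\alpha$ has determinant $\alpha^{-n-1}$, and its inverse is
\[
J=\alpha\,(\Id-\bar w\,z^{T}).
\]
Denoting the Hessian in $(z,\bar w)$ by $\partial\dbar$, the equation \eqref{E} becomes
\[
\det\Big(\Id+\frac{1}{n+1}\,J\,\partial\dbar\log(1+u)\Big)=1+u .
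\]
We have $\partial\dbar u=n(n+1)\alpha^{n-1}f\,\bar wz^T+O(\alpha^n)$, and
$J\bar wz^T=\alpha^2\,\bar wz^T$. Hence $J\partial\dbar u=O(\alpha^{n+1})$. In the same way,
$J\partial\dbar(\log(1+u)-u)=O(\alpha^{2n+2})$. Expanding the determinant, we obtain
\begin{equation}\label{lin}
\tr(J\,\partial\dbar u)=(n+1)u+O(\alpha^{2n+2}).
\end{equation}
As a function on $V\times V^*$, $u$ is homogeneous of bidegree $(0,0)$. By Euler's identity,
$\tr(J\partial\dbar u)=-\alpha\,\Box u$. The function $f$ has bidegree $(-n-1,-n-1)$, and Euler's
identity also gives
\[
\Box(\alpha^{n+1}f)=\alpha^{n+1}\Box f-(n+1)\alpha^nf .
\]
Therefore, \eqref{lin} says that $\alpha^{n+2}\Box f=O(\alpha^{2n+2})$. This proves \eqref{box}.

\medskip\noindent{\bf Step 2.} By Lemma \ref{quadratic} (iii), we can choose $z\in Z$ close to $p$, such
that $z$ and $gz$ span a plane which contains none of the vectors $g^2z$, $g_2z,\dots,g_Nz$.
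Since $p\neq gp$, there are covectors close to $\langle\cdot,q\rangle$ which vanish on this
plane. Let $\zeta$ be a generic one. At the point $(z,\zeta)$, we have
\[
\alpha=\beta=0,\qquad \zeta(g^2z)\neq0,\qquad \zeta(g_iz)\neq0\ \text{ for }i\geq2 .
\]
Near this point, $f$ is the sum of $\beta^{-n-1}$ and a holomorphic function. A direct
computation gives
\[
\Box\,\beta^{-n-1}=(n+1)(n+2)\,\frac{\zeta(g^2z)}{\beta^{n+3}}-(n+1)\,\frac{\tr g}{\beta^{n+2}} .
\]
Since $z$ and $gz$ are independent, we can approach $(z,\zeta)$ through points with $\alpha=0$ and
$\beta\neq0$. Along such points, $\Box f$ is unbounded. This contradicts \eqref{box}.
\end{pf}

\section{Bergman-Einstein spaces}

\subsection{Boundaries with a double point}\label{sub_general}

We can now prove Theorem \ref{main}. The implication (ii) $\Rightarrow$ (i) is classical.
Assume (i). By Theorem \ref{HL}, the boundary $M$ is spherical. By Lemma \ref{MA}, the
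Bergman kernel satisfies \eqref{E}.

Suppose that $M$ has a double point $(\psi,p,p')$, with transition $g$. Apply Proposition
\ref{continuation} at $p$, numbering the points so that $p_1=p'$. The points $p_i$ are
distinct, so the $g_i$ are pairwise non-proportional. The right side of \eqref{poles} is
meromorphic on the connected set $Z\times W$, and satisfies \eqref{E} on $Z\times(W\cap B)$.
Therefore, it satisfies \eqref{E} on $Z\times W$.

The set $W$ contains the point $q_0$, which is orthogonal to both $p$ and $gp$, because these
points lie in $H_0$. This contradicts Proposition \ref{cross}. Thus $M$ has no double point.
By Theorem \ref{alternative}, there is a chart defined on the whole sphere.

\subsection{Boundaries covered by a sphere}\label{sub_finite}

It remains to treat a chart $\psi:S\to M$. It is a finite covering of its image. Its deck
group $\Gamma$ is a finite group of automorphisms of $B$ which acts freely on $S$. After a
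conjugation, $\Gamma\subset U(n)$.

By Proposition \ref{filling} with $U=\C$, the chart extends to a $\Gamma$-invariant proper
holomorphic map $B\to\Omega$. Near the boundary it has $|\Gamma|$ sheets. So $B/\Gamma\to\Omega$
is a finite map of degree one, and it is an isomorphism because $\Omega$ is normal. The
pullback of the Bergman kernel to $B$ is the rational function
\[
K(z,w)=c_n\sum_{\gamma\in\Gamma}\frac{\det\gamma}{(1-\gamma z\cdot\bar w)^{n+1}}
=c_n\sum_{\gamma\in\Gamma}\langle g_\gamma z,w\rangle^{-n-1},
\]
where $g_\gamma\in G$ is proportional to $\operatorname{diag}(1,\gamma)$. It satisfies \eqref{E}
on $\PP^n\times\PP^n$. Theorem \ref{main} follows from the next proposition.

\begin{proposition}
If this function satisfies \eqref{E}, then $\Gamma$ is trivial.
\end{proposition}

\begin{pf}
Suppose that some $\gamma\in\Gamma$ is not a scalar. It has at least two eigenvalues, and none of
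them is 1, because the action on $S$ is free. Then $g_\gamma$ is not quadratic. Take any $p$ with
$g_\gamma p\neq p$, and any $q$ orthogonal to both points. Proposition \ref{cross}, with $h=0$,
gives a contradiction.

Hence $\Gamma$ is the group of $m$-th roots of unity, for some $m\geq1$. Then
$K=c_nk(x)$, where $x=z\cdot\bar w$ and
\[
k(x)=\sum_{\varepsilon^m=1}\frac{\varepsilon^n}{(1-\varepsilon x)^{n+1}} .
\]
The equation \eqref{E} becomes
\[
\Big(\frac{k'}{k}\Big)^{n-1}\Big(\frac{xk'}{k}\Big)'=(n+1)^nk .
\]
At a zero $x\in\C^*$ of $k$, the left side would have a pole. Therefore, $k$ vanishes only at 0
and at $\infty$.

Expanding in powers of $x$, we see that the order of $k$ at 0 is the least $d\geq0$ with
$d+n\equiv0\pmod m$. In particular, $d\leq m-1$. Expanding in powers of $1/x$, we see that the
order at $\infty$ is $n+m$. On the other hand, $k$ has $m$ poles of order $n+1$. Counting zeros
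and poles gives
\[
m(n+1)=d+n+m\leq2m+n-1,
\]
that is, $(m-1)(n-1)\leq0$. Since $n\geq2$, we conclude that $m=1$.
\end{pf}

Thus $\Omega$ is biholomorphic to $B$, and the proof of Theorem \ref{main} is complete.

{\small
\begin{thebibliography}{EXX}

\bibitem[BA]{BA} B. Berndtsson, M. Andersson, {\em Henkin-Ramirez formulas with weight
factors}, Ann. Inst. Fourier {\bf 32} (1982), 91--110.

\bibitem[Bo]{Bo} A. Boggess, {\em CR manifolds and the tangential Cauchy-Riemann complex},
CRC Press, 1991.

\bibitem[C]{C} S.-Y. Cheng, {\em Open problems}, Conference on Nonlinear Problems in
Geometry (Katata, 1979), Tohoku University, 1979.

\bibitem[CM]{CM} S. S. Chern, J. K. Moser, {\em Real hypersurfaces in complex manifolds},
Acta Math. {\bf 133} (1974), 219--271.

\bibitem[D]{D} J.-P. Demailly, {\em Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un
fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete},
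Ann. Sci. \'Ecole Norm. Sup. {\bf 15} (1982), 457--511.

\bibitem[EXX]{EXX} P. Ebenfelt, M. Xiao, H. Xu, {\em On the classification of normal Stein
spaces and finite ball quotients with Bergman-Einstein metrics}, Int. Math. Res. Not. (2022).

\bibitem[Fr]{Fr} D. Fried, {\em Closed similarity manifolds}, Comment. Math. Helv. {\bf 55}
(1980), 576--582.

\bibitem[FW]{FW} S. Fu, B. Wong, {\em On strictly pseudoconvex domains with K\"ahler-Einstein
Bergman metrics}, Math. Res. Lett. {\bf 4} (1997), 697--703.

\bibitem[GSa]{GSa} S. Ganguly, S. Sahi, {\em On the classification of Stein spaces with
Bergman-Einstein metrics}, arXiv:2607.14621.

\bibitem[GSi]{GSi} S. Ganguly, S. Sinha, {\em Bergman-Einstein metrics on two-dimensional Stein
spaces}, Michigan Math. J.

\bibitem[HL]{HL} X. Huang, X. Li, {\em Bergman-Einstein metric on a Stein space with a strongly
pseudoconvex boundary}, Comm. Anal. Geom. {\bf 31} (2023).

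\bibitem[HX1]{HX1} X. Huang, M. Xiao, {\em Bergman-Einstein metrics, a generalization of Kerner's
theorem and Stein spaces with spherical boundaries}, J. Reine Angew. Math. {\bf 770} (2021),
183--203.

\bibitem[HX2]{HX2} X. Huang, M. Xiao, {\em A uniformization theorem for Stein spaces}, Complex
Anal. Synerg. {\bf 6} (2020).

\bibitem[KP]{KP} R. S. Kulkarni, U. Pinkall, {\em A canonical metric for M\"obius structures and
its applications}, Math. Z. {\bf 216} (1994), 89--129.

\bibitem[Mi]{Mi} R. Miner, {\em Spherical CR manifolds with amenable holonomy}, Internat. J. Math.
{\bf 1} (1990), 479--501.

\bibitem[NS]{NS} S. Nemirovski, R. Shafikov, {\em Conjectures of Cheng and Ramadanov}, Russian
Math. Surveys {\bf 61} (2006), 780--782.

\bibitem[OV]{OV} L. Ornea, M. Verbitsky, {\em Sasakian structures on CR-manifolds}, Geom. Dedicata
{\bf 125} (2007), 159--173.

\end{thebibliography}
}

\end{document}
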